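\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}

\newcommand{\bb}{\mathbb}
\newcommand{\mbf}{\mathbf}
\newcommand{\mrm}{\mathrm}
\newcommand{\cl}{\mathcal}
\newcommand{\Fq}{\bb{F}_q}
\newcommand{\Fqb}{\overline{\bb{F}}_q}
\newcommand{\Fr}{\mrm{Fr}}
\newcommand{\St}{\mrm{St}}
\newcommand{\Hur}{\mrm{Hur}}
\newcommand{\Conf}{\mrm{Conf}}
\newcommand{\ran}{r_{\mrm{an}}}
\newcommand{\ralg}{r_{\mrm{alg}}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Growth of the rank over non-abelian extensions]{Growth of the rank of elliptic curves over non-abelian extensions of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a global function field with constant field $\Fq$ of characteristic greater than $n\ge3$, and let $E_{/F}$ be an elliptic curve with a place of multiplicative reduction. Order the $S_n$-extensions of $F$ of degree $n$ by discriminant. We prove that the analytic rank of $E$ is unchanged over half of them and grows by exactly one over the other half, up to a proportion $\varepsilon$, for every fixed $q$ that is large in terms of $\varepsilon$, $n$, the genus of $F$ and the degree of the discriminant of $E$. For $n\ge4$ we prove that the Mordell--Weil rank grows by exactly one over a positive proportion of these extensions, whatever the rank of $E(F)$. Both results come from a theorem about an arbitrary finite group $G$: for all but a proportion $\varepsilon$ of the regular $G$-extensions of $F$, every non-trivial irreducible Artin twist of $L(E/F,s)$ vanishes at the center to the least order that its functional equation allows.
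\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An elliptic curve $E$ over a global field $F$ has two ranks over each finite extension $K$: the rank $\ralg(E/K)$ of the group $E(K)$, and the order of vanishing $\ran(E/K)$ of $L(E/K,s)$ at $s=1$. The Birch and Swinnerton-Dyer conjecture says that they agree, and one expects that for most $K$ they grow only as much as root numbers force them to. Fornea \cite{Fo} proved that a modular elliptic curve over a totally real field, with odd conductor and a multiplicative prime, gains analytic rank over a positive proportion of quintic extensions. He regarded this as evidence for a construction of points over $S_5$-extensions similar to that of Heegner points. Lemke Oliver and Thorne \cite{LOT} then predicted that, in each degree $n$, the rank is unchanged over half of the $S_n$-fields and grows by one over the other half. They found new points over $X^{c_n-\varepsilon}$ fields of discriminant at most $X$, where $c_n\to1/4$.

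A root number gives neither an upper bound for the growth nor a rational point. We obtain both when $F$ is a function field whose constant field $\Fq$ is fixed and large. Let $G$ be any finite group with $(q,6|G|)=1$ and let $E_{/F}$ be non-isotrivial. Theorem \ref{allG} says that, outside a proportion $\varepsilon$ of the regular $G$-extensions, every non-trivial irreducible representation $\varrho$ of $G$ satisfies
\begin{equation}\label{minimal}
\mrm{ord}_{s=1}L(E,\varrho,s)=
\begin{cases}
1&\text{if $\varrho$ is orthogonal and the root number $w(E,\varrho)$ is $-1$},\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Theorem \ref{abelian} is a version for abelian varieties. When $E$ has a multiplicative place, Theorem \ref{half} gives the two halves predicted in \cite{LOT} up to $\varepsilon$. It does so for the analytic rank in general, and for the Mordell--Weil rank if $L(E/F,1)\ne0$. Finally, Theorem \ref{points} shows that for every $n\ge4$, and with no assumption on the rank of $E(F)$,
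\[
\#\{K/F\text{ of degree $n$ with group }S_n:\ |\mrm{Disc}(K/F)|\le X,\ \ralg(E/K)=\ralg(E/F)+1\}\asymp X.
\]
For $n=5$ this produces, over function fields, the points that Fornea hoped for. We prove nothing over number fields, and for a single $q$ we do not show that the exceptional proportion is zero.

The closest earlier results concern $G=\bb{Z}/2\bb{Z}$. Ellenberg and Landesman \cite{EL} proved the minimalist conjecture for Selmer ranks of quadratic twists over function fields, with the limits taken in our order, and Landesman and Levy \cite{LL} computed the moments of the Selmer groups for fixed $q$. We follow their method, which originates in \cite{EVW}, and the stability theorem of \cite{LL} is an essential input. Katz \cite{Ka} treated abelian twists with $q$ tending to infinity first, and Ulmer \cite{Ul} proved non-vanishing theorems for certain solvable twists after extending the constants. Over $\bb{Q}$, Goldfeld's conjecture has been announced in \cite{OAI}, following the work of Smith \cite{Sm}. We know of no earlier result, over any fixed global field, that gives new points over a positive proportion of the $S_n$-extensions for some $n\ge5$.

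\subsubsection*{Strategy of the proof.}
Choose a prime $\ell$ of size about $1/\varepsilon$ or larger. Modulo $\ell$, the function $L(E,\varrho,s)$ is the characteristic polynomial of Frobenius on a vector space $H$ over $\bb{F}_\ell$. An excess zero forces either two independent fixed vectors or an isotropic one. We show that both events are rare by bounding the average number of fixed vectors; compare \cite{BS} and \cite{ELS}. A $G$-extension together with a fixed vector is a rational point on a Hurwitz scheme, and by \cite{LL} every geometrically connected component of dimension $N$ has about $q^N$ points, uniformly in $N$. So we are left with the following question.
\begin{quote}
How many orbits does the braid group have on the pairs consisting of a $G$-cover in a given component and a non-zero vector of $H$?
\end{quote}
For quadratic twists the answer is given by Hall's theorem on big monodromy \cite{Ha}. In Theorem \ref{orbits} we answer it for every $G$ and $\varrho$: there are at most $\ell$ orbits if $\varrho$ is orthogonal, and only one otherwise. The proof moves the cohomology class into a disc and computes its lifting invariant there. Stable classifications of covers in this spirit appear in \cite{DT} and \cite{Sa}, and related monodromy theorems in characteristic zero in \cite{LLS}.

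The Gross--Zagier formula over $K$ does not find a new point when $E(F)$ is already infinite. We apply it instead over the field of degree $n(n-1)/2$ attached to unordered pairs of embeddings of $K$. Over that field, a quadratic twist of $E$ has $L$-function $L(E,\St,s)L(E,\wedge^2\St,s)$, where $\St$ is the standard representation of $S_n$. The factor $L(E/F,s)$ is absent. We control both remaining factors by \eqref{minimal}, and we choose their signs independently by letting $K$ ramify at a multiplicative place.

\section{On braid orbits}

\subsubsection*{Lifting invariants.}
Let $\Gamma$ be a finite group and $c$ a union of non-trivial conjugacy classes that generates it. Set
\[
U(c)=\big\langle [x],\ x\in c\ \big|\ [x][y][x]^{-1}=[xyx^{-1}]\big\rangle .
\]
The natural map $U(c)\to\Gamma$ is a central extension. An element of $U(c)$ has a multidegree, which counts its symbols in each conjugacy class. For a tuple $\mbf{x}=(x_1,\dots,x_N)$ in $c$, the element $[\mbf{x}]=[x_1]\cdots[x_N]$ is invariant under the Hurwitz moves $(x,y)\mapsto(y,y^{-1}xy)$ on adjacent entries. The next theorem is due to Conway--Parker, Fried--V\"olklein and Ellenberg--Venkatesh--Westerland.

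\begin{theorem}[\cite{Wo}, Theorem 3.1]\label{CP}
There is an integer $N_1$ with the following property. The map $\mbf{x}\mapsto[\mbf{x}]$ is a bijection from the Hurwitz classes of tuples that generate $\Gamma$ and meet every class of $c$ at least $N_1$ times, to the elements of $U(c)$ whose multidegree is at least $N_1$ in every coordinate.
\end{theorem}

Applying it to $[\mbf{b}]^{-1}[\mbf{x}]$, we get the following consequence.
\begin{itemize}
\item[$(*)$] Let $\mbf{b}$ be a tuple in $c$ of length $k$. If $\mbf{x}$ generates $\Gamma$ and meets every class at least $N_1+k$ times, then $\mbf{x}$ is Hurwitz equivalent to some $(\mbf{b},\mbf{y})$ in which $\mbf{y}$ generates $\Gamma$.
\end{itemize}

Now let $G$ be a finite group, $\ell\nmid2|G|$ a prime, and $W$ a non-trivial absolutely irreducible $\bb{F}_\ell[G]$-module. Let $V$ be a symplectic space over $\bb{F}_\ell$ and $\Pi\subset\mrm{Sp}(V)$ an absolutely irreducible subgroup. Put
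\[
M=V\otimes W,\qquad \Gamma=M\rtimes G,\qquad\widehat\Gamma=M\rtimes(G\times\Pi)=\Gamma\rtimes\Pi .
\]
The $(G\times\Pi)$-module $M$ is absolutely irreducible. For a generating union $c$ of non-trivial classes of $G$, let $\tilde c$ be the set of $\Gamma$-conjugates of the elements of $c$. It generates $\Gamma$ because $M_G=0$. Its classes correspond bijectively to those of $c$ and are stable under $\Pi$. Hence $\Pi$ acts on the central subgroup
\[
P=\ker\big(U(\tilde c)\longrightarrow\Gamma\times U(c)\big).
\]

\begin{lemma}\label{P}
The group $P$ is finite. Its group of coinvariants $P_\Pi$ has order at most $\ell$ if $W$ is orthogonal, and is trivial otherwise.
\end{lemma}
\begin{proof}
Let $R$ be the kernel of $U(\tilde c)\to U(c)$. The inclusion $c\subset\tilde c$ splits this map compatibly with $G\subset\Gamma$, so $R$ is a central extension of $M$ by $P$. As a normal subgroup, $R$ is generated by the elements $[mxm^{-1}][x]^{-1}$ with $m\in M$ and $x\in c$. Such an element is the commutator of $[x]$ with a lift of $m$ to $R$. Conjugation on $R^{\mrm{ab}}$ factors through $G$, and it follows that $(R^{\mrm{ab}})_G=0$. In the exact sequence
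\[
\mrm{H}_1(G,M)\longrightarrow P/[R,R]\longrightarrow(R^{\mrm{ab}})_G
\]
the first term also vanishes, because $\ell\nmid|G|$. Thus $P=[R,R]$, and the commutator gives a $\Pi$-equivariant surjection $(\wedge^2M)_G\to P$. The dual of $(\wedge^2M)_{G\times\Pi}$ is the space of invariant alternating forms on $V\otimes W$. By Schur's lemma it is a line if $W$ is orthogonal, and zero otherwise.
\end{proof}

\subsubsection*{Covers of a surface.}
Let $\Sigma$ be a compact connected oriented surface with boundary circles $\partial_0,\dots,\partial_k$, and choose points $*_j\in\partial_j$. Choose arcs $\alpha_1,\dots,\alpha_r$ from $*_0$ to these points, with disjoint interiors, that cut $\Sigma$ into a disc. Let $D$ be a set of $N$ points inside the disc, and let $\gamma_1,\dots,\gamma_N$ be standard loops around them, based at a corner lying over $*_0$.

A \emph{framed cover} with values in a finite group is a homomorphism $\psi$ to that group from the fundamental groupoid of $\Sigma\setminus D$ based at the points $*_j$. It is \emph{connected} if it is surjective on $\pi_1(\Sigma\setminus D,*_0)$. To give $\psi$ is to give the tuples
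\[
\mbf{x}=(\psi(\gamma_i)),\qquad\mbf{a}=(\psi(\alpha_i)),\qquad\mbf{d}=(\psi(\partial_j)),
\]
subject to one relation: $x_1\cdots x_N$ is the value at $(\mbf{a},\mbf{d})$ of the boundary word of the disc. The braid group of $N$ points in $\Sigma$ acts on framed covers and fixes $\mbf{d}$.

\begin{lemma}\label{moves}
The following operations preserve the braid orbit of a framed cover.
\begin{itemize}
\item[(I)] Apply a Hurwitz move to $\mbf{x}$.
\item[(II)] Let $\mbf{b}$ be a block of consecutive entries of $\mbf{x}$ with product $1$, such that the cover obtained by deleting $\mbf{b}$ is connected. Conjugate $\mbf{b}$ by any element of the group.
\item[(III)] Let $\mbf{x}=(\mbf{b},\mbf{y})$, let $m$ be the product of $\mbf{b}$, and write the boundary word as $w_1\alpha_i^{e}w_2\alpha_i^{-e}w_3$ with $e=\pm1$. Replace $a_i^{e}$ by $\psi(w_1)^{-1}m^{-1}\psi(w_1)a_i^{e}$, and replace $\mbf{x}$ by $(\mbf{y},h^{-1}\mbf{b}h)$, where $h=\psi(w_1)\psi(w_3)$.
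\end{itemize}
\end{lemma}
\begin{proof}
Operation (I) comes from braids in the disc. For (II), enclose the points of $\mbf{b}$ in a small disc and push it along a loop that avoids the other points. The cover outside the small disc extends across it, so the coordinates other than $\mbf{b}$ do not change. The block is conjugated by the monodromy of the loop, which can be chosen arbitrarily. For (III), push the points of $\mbf{b}$ along $w_1$ and across $\alpha_i$. They re-enter the disc through the second copy of $\alpha_i$, and we bring them back along $w_3$. The new value of $w_1\alpha_i^e$ is $m^{-1}$ times the old one, and the other arcs are not crossed. This gives the stated formulas.
\end{proof}

\begin{lemma}\label{generate}
Consider a connected framed cover with values in a finite group. Let $\Gamma$ be a normal subgroup of that group and $c$ a generating union of conjugacy classes of $\Gamma$. Suppose that $\mbf{x}$ has entries in $c$ and meets every class more than $|\Gamma|^3$ times. Then one can make $\mbf{x}$ generate $\Gamma$ by using (I), and by using (II) with conjugating elements in $\Gamma$.
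\end{lemma}
\begin{proof}
In a given class some element $x$ occurs more than $|\Gamma|^2$ times. By (I) we bring to the front $|\Gamma|$ blocks $(x,\dots,x)$ of length $|\Gamma|$, leaving a further copy of $x$ behind. Each block has product $1$, and the further copy ensures that (II) applies to it. We conjugate the blocks so that they contain the whole class of $x$. Then we treat the next class in the same way, working with the entries after these blocks.
\end{proof}

We return to the groups $\Gamma=M\rtimes G$ and $\widehat\Gamma$, and fix a surjection $\theta:\pi_1(\Sigma)\to\Pi$. A surjection $\varphi:\pi_1(\Sigma\setminus D)\to G$ makes $M$ a module over $\pi_1(\Sigma\setminus D)$ through $(\varphi,\theta)$. Let $H_\varphi\subset\mrm{H}^1(\Sigma\setminus D,M)$ be the space of classes that vanish on every boundary circle and on a small circle around every point of $D$. A pair $(\varphi,\xi)$ with $\xi\in H_\varphi$ defines a $\Gamma$-conjugacy class of lifts of $\theta$ to $\widehat\Gamma$, and the braid group acts on such classes.

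\begin{definition}
We say that $\varphi$ is \emph{$N_0$-rich} if $G$ is generated by the conjugacy classes that occur as local monodromy at $N_0$ or more points of $D$.
\end{definition}

\begin{theorem}\label{orbits}
There is an integer $N_0$, depending only on $G$, $\ell$ and $\dim V$, with the following property. If $\varphi$ is $N_0$-rich, then the pairs $(\varphi,\xi)$ with $\xi\in H_\varphi\setminus\{0\}$ lie in at most $\ell$ braid orbits. They lie in a single orbit if $W$ is not orthogonal.
\end{theorem}
\begin{proof}
Let $c$ be the union of the non-trivial classes that occur at least $N_0$ times. We remove a small disc around every other point of $D$ and regard its boundary as a boundary circle of $\Sigma$. This can only reduce the supply of braids. The conditions imposed below on $N_0$ depend only on $(\widehat\Gamma,c)$ and not on $\Sigma$, so there are finitely many of them.

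Fix a framing of $(\varphi,\theta)$, with coordinates $(\mbf{x}_0,\mbf{a}_0,\mbf{d}_0)$ in $G\times\Pi$. A non-zero $\xi\in H_\varphi$ gives a framed cover $\psi$ with values in $\widehat\Gamma$ that lifts it. The entries of $\mbf{x}$ lie in $\tilde c$ because $\xi$ is trivial around $D$. Since $\xi$ is trivial on the boundary, we may change the framings by elements of $M$ so that $\mbf{d}=\mbf{d}_0$.

The cover $\psi$ is connected. Indeed, the image of $(\varphi,\theta)$ contains $c\times\{1\}$, so it is $G\times\Pi$. The image of $\psi$ therefore meets $M$ in a submodule. If this submodule were zero, $\xi$ would be inflated from $\mrm{H}^1(G\times\Pi,M)$, which vanishes because $\ell\nmid|G|$ and $M^G=0$. By Lemma \ref{generate} we may now assume that $\mbf{x}$ generates $\Gamma$.

Every $m\in M$ is the product of a tuple $\mbf{b}$ in $\tilde c$ of length at most $|\Gamma|$. By $(*)$ and (III), we can therefore multiply one $a_i$ by any element of $M$, while fixing the other entries of $\mbf{a}$ and keeping a generating tuple of the same multidegree. Doing so for $i=1,\dots,r$, we reach $\mbf{a}=\mbf{a}_0$.

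Every block that we have moved or conjugated has product $1$ in $G$, so its image in $U(c)$ is central and invariant under conjugation. Hence the image of $[\mbf{x}]$ in $U(c)$ is still $[\mbf{x}_0]$. Its image in $\Gamma$ is determined by $(\mbf{a}_0,\mbf{d}_0)$. So $[\mbf{x}]$ belongs to a coset of $P$ that does not depend on $\xi$, and by Theorem \ref{CP} it determines the braid orbit.

By Lemma \ref{P}, it remains to show that the orbit does not change when $[\mbf{x}]$ is multiplied by $\pi(z)z^{-1}$, for $z\in P$ and $\pi\in\Pi$. The element $u=\prod_{x\in\tilde c}[x]^{N_1|\Gamma|}$ is central, maps to $1\in\Gamma$ and is fixed by $\Pi$. By Theorem \ref{CP} we have $zu=[\mbf{b}]$ for a tuple $\mbf{b}$ with product $1$ and length at most $N_1|\Gamma|^2$. By $(*)$ we may write $\mbf{x}=(\mbf{b},\mbf{y})$ with $\mbf{y}$ generating $\Gamma$. As $\theta$ is surjective, (II) allows us to conjugate $\mbf{b}$ by $\pi\in\widehat\Gamma$. This replaces $zu$ by $\pi(z)u$.
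\end{proof}

\begin{proposition}\label{components}
(a) The connected framed $G$-covers of $\Sigma$ with a given multidegree form a number of braid orbits that is bounded in terms of $G$ and $\Sigma$.

(b) Let $G=S_n$, and let $N$ be large in terms of $n$. The connected framed covers with a given $\mbf{d}$, for which $\mbf{x}$ consists of $N$ transpositions, form at most one braid orbit. Such covers exist if $N$ and all the permutations $d_j$ are even.
\end{proposition}
\begin{proof}
(a) As long as some element occurs more than $|G|$ times, we extract a constant block of length $|G|$ as in Lemma \ref{generate} and conjugate it to a fixed representative of its class. At most $|G|^2$ entries remain. The blocks commute up to Hurwitz moves, so the orbit is determined by the multidegree, the remaining entries, $\mbf{a}$ and $\mbf{d}$.

(b) Let $c$ be the class of transpositions. By Lemma \ref{generate}, $(*)$ and (III), we may assume that $\mbf{x}$ generates $S_n$ and that every $a_i$ is $1$. The product of $\mbf{x}$ is then determined by $\mbf{d}$. The central element $[\tau]^2$ does not depend on $\tau\in c$, and the quotient of $U(c)$ by it is $S_n$, by the Coxeter presentation. So an element of $U(c)$ is determined by its degree and its image in $S_n$, and uniqueness follows from Theorem \ref{CP}. For existence, take $a_i=1$ and write the required even permutation as a product of $N$ transpositions generating $S_n$.
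\end{proof}

\section{Hurwitz schemes}

\subsubsection*{Cohomological estimate.}
For a finite group $\Gamma$, let $\Hur_N(\Sigma,\Gamma)$ be the covering space of the configuration space of $N$ unordered points in the interior of $\Sigma$ whose fiber at $D$ is $\mrm{Hom}(\pi_1(\Sigma\setminus D,*_0),\Gamma)$.

\begin{theorem}[Landesman--Levy]\label{LL}
There are constants $I,J$, depending only on $\Sigma$ and $\Gamma$, such that for all $N$ and $i$ every connected component $Z$ of $\Hur_N(\Sigma,\Gamma)$ satisfies
\[
\dim\mrm{H}_i(Z,\bb{Q})\le\max_{N'\le Ii+J}\dim\mrm{H}_i\big(\Hur_{N'}(\Sigma,\Gamma),\bb{Q}\big).
\]
\end{theorem}

This is the form in which we use homological stability for finite bijective Hurwitz modules (\cite{LL}, \S1.4). That theorem says that $\mrm{H}_i$ does not depend on the number of branch points of a given type once this number exceeds a linear function of $i$. One applies it, one type at a time, to the module of $\Gamma$-covers of $\Sigma$ and to its finitely many submodules.

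The configuration space of $N'$ points has a Fox--Neuwirth stratification whose number of cells is at most exponential in $N'$, and the degree of the covering is also exponential in $N'$ (see \cite{EL}). Hence there is $\kappa=\kappa(\Sigma,\Gamma)$ such that
\begin{equation}\label{betti}
\dim\mrm{H}_i(Z,\bb{Q})\le\kappa^i\qquad\text{for all $Z$ and all $i\ge1$}.
\end{equation}

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\Fq$, of characteristic $p$ and with function field $F$. Let $S$ be a non-empty finite set of places of total degree $t$, with $2g-2+t>0$. Put $C^\circ=C\setminus S$, and let $\Conf_N$ be the scheme of reduced effective divisors $D$ of degree $N$ on $C^\circ$.

Let $\cl{G}$ be a finite \'etale group scheme on $C^\circ$, of order prime to $p$ and tamely ramified along $S$. The geometric isomorphism classes of $\cl{G}$-torsors on the curves $C^\circ\setminus D$ form a finite \'etale cover $\Hur_N(\cl{G})\to\Conf_N$ (\cite{SGA1}, XIII, \S2). A class fixed by Frobenius descends to $\Fq$, and its descents have total mass one when each is weighted by $1/|\mrm{Aut}|$. So the number of $\Fq$-points of a union of components is the weighted number of the corresponding torsors over $\Fq$.

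\begin{proposition}\label{count}
Let $Z$ be a geometrically connected component of $\Hur_N(\cl{G})$ defined over $\Fq$. If $q$ is large, then
\[
\#Z(\Fq)=q^N\big(1+O(q^{-1/2})\big).
\]
The lower bound on $q$ and the implied constant depend only on $|\cl{G}|$, $g$ and $t$.
\end{proposition}
\begin{proof}
Lift $(C,S)$ to the Witt vectors of $\Fqb$, and embed this ring in $\bb{C}$. By tameness $\cl{G}$ lifts, and so does $\Hur_N(\cl{G})$. The space of ordered configurations is the complement of a relative normal crossings divisor in a smooth proper scheme, namely a fiber of $\overline{\cl{M}}_{g,t+N}\to\overline{\cl{M}}_{g,t}$. We apply (\cite{EVW}, Proposition 7.7) over this space and take $S_N$-invariants. It follows that the components of $\Hur_N(\cl{G})$ over $\Fqb$ and over $\bb{C}$ correspond to each other and have the same Betti numbers.

Over $\bb{C}$, the curve $C^\circ$ is the interior of a surface $\Sigma$, and $\cl{G}$ is a finite group $\Gamma$ with an action $\theta:\pi_1(\Sigma)\twoheadrightarrow\Pi\subset\mrm{Aut}(\Gamma)$. Torsors are $\Gamma$-conjugacy classes of lifts of $\theta$ to $\Gamma\rtimes\Pi$. Thus $Z_{\bb{C}}$ is finitely covered by a component of $\Hur_N(\Sigma,\Gamma\rtimes\Pi)$, and it satisfies \eqref{betti} by transfer. The trace formula, Poincar\'e duality and Deligne's bounds give $|\#Z(\Fq)-q^N|\le q^N\sum_{i\ge1}\kappa^iq^{-i/2}$.
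\end{proof}

We always take $q$ so large that the factor $1+O(q^{-1/2})$ lies between $2/3$ and $4/3$.

\subsubsection*{Families of $G$-extensions.}
Let $G\ne1$ be a finite group of order prime to $p$. A \emph{regular $G$-extension} is a conjugacy class of continuous homomorphisms $\varphi:G_F\to G$ that are surjective on $G_{F\Fqb}$. Let $\cl{X}_N\subset\Hur_N(G)$ be the open and closed locus of geometrically connected covers that ramify at every point of $D$. Every regular $G$-extension gives an $\Fq$-point of exactly one $\cl{X}_N$.

A \emph{family} is the set of regular $G$-extensions lying on one geometrically connected component $Z$. It has $|Z(G)|\cdot\#Z(\Fq)$ elements, where $Z(G)$ is the center. After fixing compatible roots of unity, each geometric point of $D$ has a local monodromy class. So a family has a multidegree $\nu$, and it makes sense to say that it is $N_0$-rich. The inertia classes at $S$ are also constant in a family.

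\begin{proposition}\label{rich}
Let $q$ be large in terms of $|G|,g,t$, and order the regular $G$-extensions by the degree of the sum of their ramified places. For every $N_0$, the $N_0$-rich extensions have density one.
\end{proposition}
\begin{proof}
Let $b$ be the number of orbits of $x\mapsto x^q$ on the non-trivial conjugacy classes of $G$. The multidegree of an extension is constant on these orbits. If the extension is not $N_0$-rich, one of these $b$ values is less than $N_0$. By Propositions \ref{components}(a) and \ref{count}, the number of such extensions with $N\le B$ is $\ll B^{b-2}q^B$. It suffices to construct $\gg B^{b-1}q^B$ extensions with $N\le B-t$.

For each orbit $O$ choose an element $x_O$ in one of its classes, of order $e$ say. The elements $x_O$ generate $G$, since the subgroup they generate meets every conjugacy class. Choose an irreducible polynomial whose degree $d$ satisfies $e(q-1)\mid q^d-1$. Class field theory gives an $\langle x_O\rangle$-cover of $\bb{P}^1_{\Fq}$ that is split at infinity, totally ramified at this polynomial and unramified elsewhere. We normalize it so that its local monodromies are the elements $x_O^{q^i}$. Its multidegree $\nu_O$ is then supported on $O$.

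Let $m_O\ge1$ be integers. Patching $m_O$ copies of these covers (\cite{Har}, \cite{Liu}) gives a geometrically connected $G$-cover of $\bb{P}^1$ over $\Fq((u))$ with multidegree $\sum m_O\nu_O$. Fix a separable map $f:C\to\bb{P}^1$. Move the branch locus by an automorphism of $\bb{P}^1$ so that it avoids $f(S)$ and the branch locus of $f$, and pull back by $f$. The pullback is geometrically connected because the two branch loci are disjoint. We obtain an $\Fq((u))$-point of some $\cl{X}_N$ with multidegree $\deg f\cdot\sum m_O\nu_O$. Its component is geometrically connected, since $\Fq$ is algebraically closed in $\Fq((u))$, and so it has at least $\frac23q^N$ rational points. Finally, there are $\gg B^{b-1}$ choices of $(m_O)$ with $B-O(1)\le N\le B-t$.
\end{proof}

\subsubsection*{Symmetric groups.}
Let $G=S_n$ with $3\le n<p$. The extensions $K/F$ of degree $n$ with Galois group $S_n$ correspond, up to isomorphism, to the conjugacy classes of surjections $G_F\to S_n$. In the rest of this section, $q$ is large in terms of $n,g,t$, and constants in $O(\cdot)$ depend only on these numbers.

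A \emph{local condition} $\Phi$ assigns to each $v\in S$ a subgroup $I_v\subset A_n$ of order at most two and an element $\sigma_v\in S_n$ centralizing it. An extension \emph{satisfies} $\Phi$ if, for each $v\in S$, some place of the Galois closure above $v$ has inertia group $I_v$ and Frobenius $\sigma_vI_v$. Let $z(\Phi)$ be the product over $v\in S$ of the orders of the centralizers of $\sigma_v$ in $N_{S_n}(I_v)/I_v$.

\begin{proposition}\label{local}
Let $N$ be even and large. Consider the $S_n$-extensions that satisfy $\Phi$ and have $N$ geometric branch points in $C^\circ$, all with transpositions as local monodromy. They belong to a single family, and their number is $z(\Phi)^{-1}q^N(1+O(q^{-1/2}))$.
\end{proposition}
\begin{proof}
The sets $S_n/I_v$, with Frobenius acting on the right through $\sigma_v$, define a finite \'etale $S$-scheme $T$ with an action of $S_n$. It has $z(\Phi)$ equivariant automorphisms over $S$. As $S_n$ has trivial center, $\cl{X}_N$ carries a universal branched cover of $C$. By tameness, its reduced fiber above $S$ is finite \'etale over $\cl{X}_N$. Over the locus where all local monodromies on $D$ are transpositions, let $\cl{X}_\Phi$ be the finite \'etale scheme of equivariant $S$-isomorphisms from $T$ to this fiber. Each of our extensions gives $z(\Phi)$ rational points of $\cl{X}_\Phi$, and there are no others.

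This construction lifts to characteristic zero as in Proposition \ref{count}. Over $\bb{C}$, a point of $\cl{X}_\Phi$ is a cover $Y\to\Sigma\setminus D$ with a marked circle above each $\partial_j$, having a prescribed stabilizer of order at most two. It comes from a framed cover in which $d_j$ is the generator of this stabilizer. By Proposition \ref{components}(b), $\cl{X}_\Phi$ is non-empty and geometrically connected.

It remains to prove \eqref{betti} for $\cl{X}_\Phi$. For each $j$ choose $\beta_j\in\mrm{H}^1(Y,\bb{F}_2)$ that is non-zero on the marked circle above $\partial_j$ and zero on the other circles above $\partial_j$. This is possible because $Y$ has further punctures above $D$. By Shapiro's lemma, $Y$ and the classes $\beta_j$ define a cover with group $\bb{F}_2[S_n]^t\rtimes S_n$, from which the marked circles can be recovered. So $\cl{X}_\Phi$ is finitely covered by a component of the Hurwitz space of this group. We conclude as in Proposition \ref{count}.
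\end{proof}

The degree $B$ of the discriminant of $K/F$ is the sum over all geometric points of $n$ minus the number of cycles of the local monodromy. It is even. We call $K$ \emph{simple} if it is unramified at $S$ and all its non-trivial local monodromies are transpositions.

\begin{proposition}\label{disc}
Let $B$ be even and large. Among the $S_n$-extensions with discriminant of degree $B$, there are $q^B(1+O(q^{-1/2}))$ simple ones and $O(q^{B-1})$ others. For fixed $N_0$, the number with fewer than $N_0$ transpositions in $C^\circ$ is $\ll_{F,S,n,N_0}(n!\,q)^{B/2}$.
\end{proposition}
\begin{proof}
The first count follows by summing Proposition \ref{local} over the unramified conditions up to conjugacy. With fewer than $N_0$ transpositions, the branch divisor $D$ in $C^\circ$ has degree $N\le(B+N_0)/2$. There are $\ll q^N$ divisors of degree $N$, and the tame fundamental group of $C^\circ\setminus D$ is generated by $N+2g+t+1$ elements. This proves the last assertion.

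Take $N_0$ as large as Proposition \ref{components}(b) requires. An extension that is not simple and has at least $N_0$ transpositions is regular and has $N=B-j$ for some $j\ge1$. At most $j$ of its $N$ local monodromies are not transpositions. If we treat these points as boundary circles, Proposition \ref{components}(b) shows that such extensions lie on at most $2(n!)^{t+j}$ components. Their number is thus $O(\sum_{j\ge1}(n!)^jq^{B-j})=O(q^{B-1})$.
\end{proof}

\section{On Artin twists}

Let $A_{/F}$ be a principally polarized abelian variety with good reduction outside $S$, and let $G\neq 1$ have order prime to $p$.

\begin{definition}
A prime $\ell\ne p$ with $\ell\equiv1\pmod{2|G|}$ is \emph{admissible} if
\begin{itemize}
\item[(a)] $A[\ell]$ is tamely ramified, and absolutely irreducible as a representation of $G_{F\Fqb}$;
\item[(b)] for each $v\in S$ there is a Galois extension of $F_v^{\mrm{nr}}$, of degree prime to $\ell$, over which $A$ is semistable with component group of order prime to $\ell$.
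\end{itemize}
\end{definition}

Condition (a) forces $2g-2+t>0$. Fix an admissible $\ell$ and an isomorphism $\overline{\bb{Q}}_\ell\cong\bb{C}$. A non-trivial irreducible representation $\varrho$ of $G$ is then realized on a $\bb{Z}_\ell$-lattice. The reduction $W$ of this lattice is non-trivial and absolutely irreducible, and it is orthogonal if and only if $\varrho$ is.

Let $N_0$ be as in Theorem \ref{orbits} for $V=A[\ell]$, and let $\varphi$ be an $N_0$-rich extension, cutting out a field $L$. On $C^\circ\setminus D$ we have the lisse sheaves $\cl{T}=T_\ell A\otimes(\varrho\circ\varphi)$ and $\cl{M}=\cl{T}/\ell$. With $j$ the inclusion into $C$, put
\[
H_\varphi=\mrm{H}^1(C_{\Fqb},j_*\cl{M}).
\]
This is the space of geometric cohomology classes that vanish on every inertia group, so it corresponds to the space $H_\varphi$ of Section 2. Its dimension is $(2g-2)\dim M+\sum_x\mrm{codim}\,M^{I_x}$, and at least $N_0$ terms of the sum are positive. After enlarging $N_0$, we have $\dim H_\varphi\ge3$.

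If $\varrho$ is orthogonal, $\cl{M}$ has a perfect alternating pairing with values in $\mu_\ell$. Duality (\cite{SGA45}, Dualit\'e, 1.3) then gives a non-degenerate quadratic form $Q:H_\varphi\to\bb{F}_\ell$, preserved by the geometric Frobenius $\Fr$. We write
\[
r(\varrho)=\mrm{ord}_{s=1}L(A,\varrho\circ\varphi,s),\qquad m(\varrho)=\dim\big(A(L)\otimes\varrho\big)^G .
\]

\begin{lemma}\label{zeros}
If $H_\varphi^{\Fr}=0$, then $r(\varrho)=0$. If $\varrho$ is orthogonal and $H_\varphi^{\Fr}$ is a line on which $Q\ne0$, then $r(\varrho)\le1$. In every case, $m(\varrho)\le\min\{r(\varrho),\dim H_\varphi^{\Fr}\}$.
\end{lemma}
\begin{proof}
Every inertia group $I$ has an open normal subgroup $I'$ of index prime to $\ell$ that is killed by $\varphi$, and over whose fixed field $A$ is semistable with component group of order prime to $\ell$. This follows from (b), because a further extension of ramification index $e$ multiplies the order of the component group by a power of $e$. The map $\cl{T}^{I'}\to\cl{M}^{I'}$ is then surjective. Averaging over $I/I'$ shows that $j_*\cl{T}/\ell=j_*\cl{M}$.

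The geometric monodromy group of $\cl{M}$ contains the image of $G$, so $\mrm{H}^0$ and $\mrm{H}^2$ of $j_*\cl{M}$ vanish. Hence $\Lambda=\mrm{H}^1(C_{\Fqb},j_*\cl{T})$ is free, $\Lambda/\ell=H_\varphi$, and
\[
L(A,\varrho\circ\varphi,s)=\det(1-q^{1-s}\Fr\mid\Lambda).
\]
So $r(\varrho)$ is at most the dimension of the generalized $1$-eigenspace of $\Fr$ on $H_\varphi$. This gives the first claim. For the second, $H_\varphi$ is the direct sum of the fixed line and its orthogonal complement, and the complement has no non-zero fixed vector. For the last, Kummer theory embeds $(A(L)\otimes\varrho)^G$ in $\Lambda^{\Fr}\otimes\overline{\bb{Q}}_\ell$, as in \cite{Ta}, and $\Lambda^{\Fr}$ is a saturated sublattice of $\Lambda$.
\end{proof}

\begin{proposition}\label{average}
Let $q$ be large in terms of $|G|,g,t,\ell,\dim A$, and let $\varphi$ range over an $N_0$-rich family. If $\varrho$ is not orthogonal, the average number of non-zero vectors in $H_\varphi^{\Fr}$ is at most $2$. If $\varrho$ is orthogonal, then for each $a\in\bb{F}_\ell$ the average number of non-zero $\xi\in H_\varphi^{\Fr}$ with $Q(\xi)=a$ is at most $2$.
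\end{proposition}
\begin{proof}
Let $Z\subset\cl{X}_N$ be the component of the family, and put $\cl{G}=(A[\ell]\otimes W)\rtimes G$. A $\cl{G}$-torsor is a $G$-torsor $\varphi$ together with a torsor $\xi$ under the corresponding sheaf $\cl{M}$. Let $\cl{Y}\subset\Hur_N(\cl{G})$ be the locus where $\varphi\in Z$ and $\xi\in H_\varphi\setminus\{0\}$. It is open and closed, because tame fundamental groups and their inertia subgroups are locally constant in $D$.

Since $\cl{M}$ has no geometric invariants, an $\cl{M}$-torsor over $\Fq$ is the same as a geometric class fixed by Frobenius. For the same reason, the automorphism group of $(\varphi,\xi)$ is the stabilizer of $\xi$ in $Z(G)$. The weighted count of torsors gives
\[
\#\cl{Y}(\Fq)=\frac1{|Z(G)|}\sum_\varphi\big(\#H_\varphi^{\Fr}-1\big),\qquad\#Z(\Fq)=\frac1{|Z(G)|}\sum_\varphi1 .
\]

As in the proof of Proposition \ref{count}, the geometric components of $\cl{Y}$ are the braid orbits of Theorem \ref{orbits}, where $\Pi$ is the geometric monodromy group of $A[\ell]$. If $\varrho$ is not orthogonal, $\cl{Y}$ is geometrically connected, and Proposition \ref{count} gives $\#\cl{Y}(\Fq)\le2\,\#Z(\Fq)$. If $\varrho$ is orthogonal, $\cl{Y}$ has at most $\ell$ geometric components. The cup product $Q$ is locally constant on $\cl{Y}$, and it takes all $\ell$ values because $\dim H_\varphi\ge3$. So each level set of $Q$ is geometrically connected, and the same estimate applies to it.
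\end{proof}

We call an extension \emph{minimal} for $A$ if $r(\varrho)\le1$ for every non-trivial irreducible orthogonal $\varrho$, and $r(\varrho)=0$ for every other non-trivial irreducible $\varrho$. For orthogonal $\varrho$ the functional equation gives $(-1)^{r(\varrho)}=w(A,\varrho)$, so this is condition \eqref{minimal}.

\begin{theorem}\label{abelian}
Let $\ell$ be admissible for $A$ and $G$, and let $q$ be large in terms of $|G|,g,t,\ell,\dim A$. In every $N_0$-rich family, the proportion of extensions that are not minimal for $A$ is at most $4|G|/(\ell-1)$.
\end{theorem}
\begin{proof}
Fix $\varrho$ and apply Proposition \ref{average}. If $\varrho$ is not orthogonal, $H_\varphi^{\Fr}\ne0$ for a proportion at most $2/(\ell-1)$ of the family. If $\varrho$ is orthogonal, $H_\varphi^{\Fr}$ contains an isotropic line for a proportion at most $2/(\ell-1)$, and it has dimension at least two for a proportion at most $2\ell/(\ell^2-1)\le2/(\ell-1)$. Now use Lemma \ref{zeros} and sum over $\varrho$.
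\end{proof}

\section{Growth of the rank}

Let $E_{/F}$ be a non-isotrivial elliptic curve, where $p\ge5$. Let $\delta$ be the degree of its minimal discriminant and $S$ its set of bad places, so that $1\le t\le\delta$.

\begin{theorem}\label{allG}
For every finite group $G\ne1$ and every $\varepsilon>0$ there is $q_0=q_0(G,g,\delta,\varepsilon)$ with the following property. Suppose that $q\ge q_0$ and $(q,6|G|)=1$, and order the regular $G$-extensions of $F$ by the degree of the sum of their ramified places. Outside a set of upper density at most $\varepsilon$, formula \eqref{minimal} holds for all non-trivial irreducible representations $\varrho$ of $G$.
\end{theorem}
\begin{proof}
The module $E[\ell]$ is tame because $p\ge5$. Its geometric monodromy group is $\mrm{SL}_2(\bb{F}_\ell)$ for every prime $\ell\ne p$ larger than a constant depending only on $g$ \cite{CH}. The curve becomes semistable over an extension of $F_v^{\mrm{nr}}$ of degree $e$ dividing $12$. The component group is then trivial or of order $-e\cdot\mrm{ord}_v\,j(E)$, and $-\mrm{ord}_v\,j(E)\le\delta$. So every prime $\ell\ne p$ with $\ell\equiv1\pmod{2|G|}$ is admissible once it is large in terms of $g$ and $\delta$.

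Choose two primes in this progression that are so large and satisfy $4|G|/(\ell-1)\le\varepsilon$. One of them differs from $p$. Theorem \ref{abelian} bounds the exceptional proportion by $\varepsilon$ in every $N_0$-rich family, and Proposition \ref{rich} completes the proof.
\end{proof}

From now on suppose that $E$ has a place $v_0$ of multiplicative reduction; this implies that $E$ is non-isotrivial. Let $w_v$ and $f_v$ be the local root number and the conductor exponent of $E$ at $v$. Consider an $S_n$-extension satisfying a local condition $\Phi$ with $I_v=1$ for $v\ne v_0$, and put $I=I_{v_0}$. For every representation $\varrho$ of $S_n$ we have
\begin{equation}\label{root}
w(E,\varrho)=w_{v_0}^{\dim\varrho^I}\det(\sigma_{v_0}\mid\varrho^I)\prod_{v\in S\setminus\{v_0\}}w_v^{\dim\varrho}\det\varrho(\sigma_v)^{f_v}.
\end{equation}
Indeed, the global root number is the product of the local ones \cite{De}. The local root number at $v$ is $\det\varrho_v(-1)$ if $v\notin S$, and it is $\det\varrho_v(-1)$ times the displayed factor if $v\in S$; see \cite{Ro} and \cite{Do} for these local computations. The product of the signs $\det\varrho_v(-1)$ is $1$ by reciprocity.

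Let $\cl{F}_n(X)$ be the set of isomorphism classes of extensions $K/F$ of degree $n$ and Galois group $S_n$ whose discriminant has norm at most $X$. For such a field,
\[
\ran(E/K)=\ran(E/F)+r(\St),\qquad\ralg(E/K)=\ralg(E/F)+m(\St).
\]
We shall use the fact that the Birch and Swinnerton-Dyer conjecture holds for every elliptic curve of analytic rank at most one over a global function field. In rank zero this is due to Tate \cite{Ta}. In rank one it is a theorem of Qiu (\cite{Qiu}, \S1.2), proved with CM points; see also \cite{Ul}.

\begin{theorem}\label{half}
Let $n\ge3$ and $\varepsilon>0$. Suppose that $E$ has a multiplicative place, that $p>n$ and that $q\ge q_0(n,g,\delta,\varepsilon)$. The following statements hold as $K$ ranges over $\cl{F}_n(X)$, for all large $X$.
\begin{itemize}
\item[(i)] The difference $\ran(E/K)-\ran(E/F)$ takes each of the values $0$ and $1$ for a proportion at least $\frac12-\varepsilon$ of the fields.
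\item[(ii)] The difference $\ralg(E/K)-\ralg(E/F)$ is zero for a proportion at least $\frac12-\varepsilon$, and its average is at most $\frac12+\varepsilon$.
\item[(iii)] If $L(E/F,1)\ne0$, then $\ralg(E/K)$ takes each of the values $0$ and $1$ for a proportion at least $\frac12-\varepsilon$.
\end{itemize}
\end{theorem}
\begin{proof}
Choose an admissible $\ell$ as in the proof of Theorem \ref{allG}, large in terms of $n$ and $\varepsilon$. By Proposition \ref{disc}, all but a proportion $O(q^{-1})$ of $\cl{F}_n(X)$ consists of simple extensions. The simple extensions with a given large $B$ form an $N_0$-rich family. By Theorem \ref{abelian}, all but a proportion $O(1/\ell)$ of them are minimal.

By Proposition \ref{local}, the Frobenius classes $(\sigma_v)_{v\in S}$ of a simple extension are distributed like those of independent uniform permutations, up to $O(q^{-1/2})$. For $I=1$ and $\varrho=\St$, formula \eqref{root} is $\mrm{sign}(\sigma_{v_0})$ times a function of the other $\sigma_v$. So each sign occurs with frequency $\frac12+O(q^{-1/2})$. This proves (i) with error $O(1/\ell+q^{-1/2})$. Statement (iii) follows, because in that case $\ran(E/K)=r(\St)$.

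The first part of (ii) follows from $m(\St)\le r(\St)$. For the average, put $k=\dim H_\varphi^{\Fr}$. In an $N_0$-rich family, Lemma \ref{zeros} gives
\[
m(\St)\le\mbf{1}_{r(\St)\ge1}+\frac{2(\ell^k-1)}{\ell^2-1},
\]
and by Proposition \ref{average} the last term has average at most $4\ell/(\ell^2-1)$. The remaining fields with discriminant of degree $B$ number $\ll(n!\,q)^{B/2}$. Each of them has $m(\St)\ll B$, by the formula for the degree of $L(E/K,s)$. Their contribution to the average tends to zero.
\end{proof}

\begin{theorem}\label{points}
Let $n\ge4$. Suppose that $E$ has a multiplicative place, that $p>n$ and that $q\ge q_0(n,g,\delta)$. Then, as $X\to\infty$,
\[
\#\big\{K\in\cl{F}_n(X):\ \ralg(E/K)=\ralg(E/F)+1\ \text{ and }\ \ran(E/K)=\ran(E/F)+1\big\}\asymp X .
\]
\end{theorem}
\begin{proof}
The upper bound follows from Proposition \ref{disc}. For the lower bound we use the two representations $\St$ and $\wedge^2\St$, which are irreducible and non-trivial.

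We first choose their root numbers. Take $I_v=1$ and $\sigma_v=1$ for $v\ne v_0$, and take $I=\langle(12)(34)\rangle$. Let $\St^\pm$ be the eigenspaces of $(12)(34)$. Then $\St^-$ is spanned by $e_1-e_2$ and $e_3-e_4$, and
\[
\St^I=\St^+,\qquad(\wedge^2\St)^I=\wedge^2\St^+\oplus\wedge^2\St^- .
\]
The permutations $(12)$ and $(13)(24)$ centralize $I$. The first acts trivially on $\St^+$ and has determinant $-1$ on $\St^-$. The second has determinant $-1$ on $\St^+$. So the homomorphism
\[
\sigma\longmapsto\big(\det(\sigma\mid\St^I),\ \det(\sigma\mid(\wedge^2\St)^I)\big)
\]
maps the centralizer of $I$ onto $\{\pm1\}^2$. By \eqref{root}, we can choose $\sigma_{v_0}$ so that every extension satisfying the resulting condition $\Phi$ has
\[
w(E,\St)=-1,\qquad w(E,\wedge^2\St)=+1 .
\]

For every large even $N$, Proposition \ref{local} gives at least $\frac23(n!)^{-t}q^N$ such extensions. Their discriminants have degree $N+2\deg v_0$, and they lie in one $N_0$-rich family, which has at most $\frac43q^N$ members. Choose an admissible $\ell$ with $4\,n!/(\ell-1)\le\frac14(n!)^{-t}$. By Theorem \ref{abelian}, at least $\frac13(n!)^{-t}q^N$ of these extensions are minimal. We obtain $\gg X$ fields $K\in\cl{F}_n(X)$ with
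\[
r(\St)=1,\qquad r(\wedge^2\St)=0 .
\]

Let $K$ be one of them and $L$ its Galois closure. Put $K_2=L^{S_2\times S_{n-2}}$, and let $E'$ be the twist of $E_{/K_2}$ by the quadratic extension $L^{S_{n-2}}/K_2$. The representation induced from $\mrm{sign}\boxtimes\mbf{1}$ on $S_2\times S_{n-2}$ is the exterior square of the permutation representation, that is, $\St\oplus\wedge^2\St$. Hence
\[
L(E'/K_2,s)=L(E,\St,s)\,L(E,\wedge^2\St,s)
\]
has a simple zero at $s=1$. By Qiu's theorem and Frobenius reciprocity,
\[
1=\ralg(E'/K_2)=m(\St)+m(\wedge^2\St).
\]
Lemma \ref{zeros} gives $m(\wedge^2\St)\le r(\wedge^2\St)=0$. Therefore $m(\St)=1$, which means that $\ralg(E/K)=\ralg(E/F)+1$.
\end{proof}

\end{document}
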